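# Rényi–Wehrl inequalities of real order for SU(r,n) coherent states

Claude

*Autonomous unpublished manuscript*

**Abstract.** The scalar holomorphic discrete series of $\mathrm{SU}(r,n)$ are realized on the ball of $r\times n$ matrices and labelled by an integer $\nu\ge r+n$. We show that their coherent states minimize the Rényi–Wehrl entropy of every real order $s\ge (r+n)/\nu$, and that they are the only minimizers when $s\neq1$. In higher rank this was known for integer $s\ge 2$. The result follows from an inequality for plurisubharmonic functions, which also determines the contractive embeddings $A^p_\alpha\subset A^q_\beta$ of weighted Bergman spaces whenever $r+n\le\alpha<\beta$ and $[\alpha,\beta]$ contains an integer. The proof uses a larger group $\mathrm{SU}(r,m)$ and analytic continuation in the weight.

## Introduction

The Husimi function of a quantum state is a probability density on phase space, and its entropy measures how far the state is from being classical. Wehrl [1] conjectured, and Lieb [2] proved, that the coherent states of the harmonic oscillator minimize this entropy. Lieb and Solovej obtained the same result for $\mathrm{SU}(2)$ and for the symmetric representations of $\mathrm{SU}(N)$ [3].

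For non-compact groups, the question becomes one about sharp embeddings between weighted Bergman spaces. The conjecture of Lieb and Solovej for $\mathrm{SU}(1,1)$ [4] was proved by Kulikov [5], and a recent preprint of Kalaj [6] treats $\mathrm{SU}(1,n)$. Both rest on the isoperimetric property of geodesic balls. This route is specific to rank one, since in higher rank the level sets of a coherent state are no longer geodesic spheres.

The best results we know of in higher rank are those of Zhang [7] and of van Haastrecht and Zhang [8], which extend an inequality of Burbea [9]. They cover all holomorphic discrete series, but they use tensor powers. They therefore give the sharp $L^2\to L^{2s}$ inequality only for integer $s$.

Here we settle the problem for all real $s>1$ and all scalar holomorphic discrete series of $\mathrm{SU}(r,n)$, including those of the conformal group $\mathrm{SU}(2,2)$. We also obtain orders below one, and neither side of our inequality needs to be a Hilbert norm. We do not treat the other Hermitian groups, and we cover the universal cover of $\mathrm{SU}(r,n)$ only in part. The remaining cases are listed in the Discussion.

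Two ingredients of the proof are classical. A Bergman space of integer weight $m$ sits inside the Hardy space of a larger domain, here the ball of $r\times m$ matrices [10–12]. On a Hardy space one can use the argument of Frank and Lieb [13], which has its roots in [14]: move the centre of mass to the origin, then test the second variation with the coordinate functions.

The difficulty is that, for $r\ge2$ and $m<\beta<m+1$, the norm of weight $\beta$ on the larger ball is not given by a positive measure [15]. There is thus no $L^q$ norm to vary. We get around this by keeping all the zeros in a fixed function of the original variables, and varying only a zero-free factor. In the new variables only Hilbert norms then occur, and these remain positive under analytic continuation in the weight.

In Section I we describe the matrix balls and how to add columns to them. In Section II we review the Hilbert spaces and their coherent states. In Section III we state and prove the inequalities. Three lemmas and the cases of equality are proved in the appendices.

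## I. Parametrization of the matrix balls

For $r,n\ge1$ let
$$D_{r,n}=\{z\in\mathbb C^{r\times n}: zz^*<1\},\qquad \Delta(z)=\det(1-zz^*),\qquad |z|^2=\operatorname{tr}zz^* .$$
A capital index $A=(i,c)$ labels a matrix entry. The formulas of this section are standard [10, 16].

The invariant measure is $d\iota=\Delta^{-r-n}dz$. For $\nu>r+n-1$ we have the probability measure
$$d\mu_\nu=c_\nu\,\Delta^\nu d\iota,\qquad c_\nu=\pi^{-rn}\prod_{j=1}^r\prod_{k=1}^n(\nu+1-j-k). \tag{1}$$
When $n\ge r$, we denote by $\sigma$ the invariant probability measure on the Stiefel manifold $\{zz^*=1\}$.

For $a\in D_{r,n}$, the automorphism
$$g_a(z)=a+(1-aa^*)^{1/2}\,z\,(1+a^*z)^{-1}(1-a^*a)^{1/2} \tag{2}$$
sends $0$ to $a$ and has inverse $g_{-a}$. It is holomorphic near the closed ball and preserves the Stiefel manifold. Setting $j_a(z)=\Delta(a)^{1/2}/\det(1-za^*)$, we have
$$\det\big(1-g_{-a}(z)\,g_{-a}(z')^*\big)=j_a(z)\,\det(1-zz'^*)\,\overline{j_a(z')} . \tag{3}$$

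The invariant metric on 1-forms and the invariant Laplacian are
$$(dz_{ic},dz_{jd})=(1-zz^*)_{ij}(1-z^*z)_{dc},\qquad \mathcal L=\sum_{A,B}(dz_A,dz_B)\,\partial_A\bar\partial_B .$$
Since $\mathcal L\log\Delta=-rn$ and $(\partial\log\Delta,\partial\log\Delta)=|z|^2$, we have $\mathcal L\Delta^\nu=(\nu^2|z|^2-\nu rn)\Delta^\nu$. We compose this with $g_{-a}$ and use the symmetry of $\mathcal L$ with respect to $d\iota$. For $F$ smooth near the closed ball, this gives
$$\int\big(\nu^2|g_{-a}(z)|^2-\nu rn\big)\,F\,|j_a|^{2\nu}d\mu_\nu=\int(\mathcal LF)\,|j_a|^{2\nu}d\mu_\nu . \tag{4}$$
There are no boundary terms when $\nu$ is large. Both sides are analytic in $\nu$, so (4) holds for all $\nu>r+n-1$.

Let now $m=n+l$. Every point of $D_{r,m}$ can be written uniquely as
$$Z=(z,w)=\big(z,(1-zz^*)^{1/2}\zeta\big),\qquad z\in D_{r,n},\quad\zeta\in D_{r,l}.$$
We have $\Delta(Z)=\Delta(z)\Delta(\zeta)$ and $dw=\Delta(z)^l\,d\zeta$. Hence, for large $\nu$,
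$$d\mu_\nu(Z)=d\mu_\nu(z)\,d\mu_{\nu-n}(\zeta). \tag{5}$$
By transposition, there is a similar formula for adding rows.

We will need to place centres of mass at the origin.

**Lemma 1.** *Let $\varpi$ be a probability measure which either is carried by an open matrix ball, or has a bounded density with respect to $\sigma$. There is a point $a$ of the open ball such that $\int g_{-a}(z)\,d\varpi(z)=0$.*

The proof is in Appendix A.

## II. Coherent states for SU(r,n): a review

### A. The Hilbert spaces

Under $\mathrm U(r)\times\mathrm U(n)$, the polynomials on $\mathbb C^{r\times n}$ split into inequivalent irreducible subspaces $\mathcal P_\lambda$. These are labelled by the Young diagrams with at most $\min(r,n)$ rows. Let $H_\lambda$ be the product of the hook lengths of $\lambda$, and let
$$(\nu)_\lambda=\prod_{(i,j)\in\lambda}(\nu+j-i).$$
Then $\dim\mathcal P_\lambda=(r)_\lambda(n)_\lambda/H_\lambda^2$. For the Fock norm $\|\cdot\|_F$, the reproducing kernel of $\mathcal P_\lambda$ is $K_\lambda(z,z')=s_\lambda(zz'^*)/H_\lambda$, where $s_\lambda$ is the Schur function.

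We use the following results of Hua [10] and of Faraut and Korányi [16]. For every complex $\nu$,
$$\det(1-zz'^*)^{-\nu}=\sum_\lambda(\nu)_\lambda K_\lambda(z,z'). \tag{6}$$
For $\nu>r-1$ this is the reproducing kernel of a Hilbert space $\mathcal H_\nu$, with norm
$$\|f\|_\nu^2=\sum_\lambda\frac{\|f_\lambda\|_F^2}{(\nu)_\lambda}. \tag{7}$$
This is the norm of $L^2(\mu_\nu)$ when $\nu>r+n-1$, and the norm of $L^2(\sigma)$ when $\nu=n\ge r$.

Let us note three consequences.

* By (3), the map $f\mapsto j_a^\nu\,(f\circ g_{-a})$ is unitary on $\mathcal H_\nu$. Taking $\nu=n\ge r$, we see that $g_{-a}$ sends $|j_a|^{2n}d\sigma$ to $d\sigma$.

* The norm (7) of a polynomial does not change when unused rows or columns are added. Comparing moments, we see that for an integer $m\ge r+n$, the first $n$ columns of a $\sigma$-distributed $r\times m$ matrix have law $\mu_m$.

* Suppose $f$ and $f'$ are holomorphic and bounded on $(1+\delta)D_{r,n}$. For a fixed large $\nu_0$, the norms $\|f_\lambda\|_{\nu_0}$ and $\|f'_\lambda\|_{\nu_0}$ decay geometrically in $|\lambda|$. For $\operatorname{Re}\nu>r-1$, the ratio $(\nu_0)_\lambda/|(\nu)_\lambda|$ grows at most polynomially. The series for $\langle f,f'\rangle_\nu$ is therefore holomorphic in this half-plane, with local bounds that depend on $f,f'$ only through $\delta$ and their suprema.

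The last point justifies the analytic continuations made below.

### B. Coherent states and their entropies

For integers $\nu\ge r+n$, the spaces $\mathcal H_\nu$ carry the scalar holomorphic discrete series of $\mathrm{SU}(r,n)$. Their Perelomov coherent states are the unit vectors $|a\rangle=j_a^\nu$ [17].

In oscillator language, $\mathcal H_\nu$ is the $\mathrm U(\nu)$-invariant sector of $(r+n)\nu$ oscillators [18], and the coherent states are the invariant squeezed vacua. Adding columns amounts to adding oscillators, which enlarges the non-compact group.

If $\rho=\sum_k\rho_k|f_k\rangle\langle f_k|$ is a density matrix, its Husimi function is
$$Q_\rho(z)=\langle z|\rho|z\rangle=\Delta(z)^\nu\sum_k\rho_k|f_k(z)|^2 .$$
It is a probability density for $c_\nu\,d\iota$. The Rényi–Wehrl entropies are
$$S_s(\rho)=\frac1{1-s}\log\int Q_\rho^s\,c_\nu\,d\iota,\qquad S_1(\rho)=-\int Q_\rho\log Q_\rho\;c_\nu\,d\iota .$$
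For $0<p<\infty$, we write $\|f\|_{p,\nu}=(\int|f|^pd\mu_\nu)^{1/p}$ for the norm of the Bergman space $A^p_\nu$.

## III. Sharp inequalities for real exponents

### A. The inequalities

**Definition 1.** For a plurisubharmonic function $\varphi\not\equiv-\infty$ on $D_{r,n}$, let
$$\Lambda_\varphi(\nu)=\frac1\nu\log\int e^{\nu\varphi}d\mu_\nu\ \in(-\infty,+\infty].$$

Our main result is the following.

**Proposition 1.** *Let $r+n\le\alpha<\beta$, and suppose that $[\alpha,\beta]$ contains an integer. Then*
$$\Lambda_\varphi(\beta)\le\Lambda_\varphi(\alpha). \tag{8}$$
*The two sides are finite and equal if and only if $\varphi(z)=c-2\log|\det(1-za^*)|$ for some $c\in\mathbb R$ and $a\in D_{r,n}$.*

Before proving it, let us draw its consequences.

**Proposition 2.**

*(a) Let $\alpha,\beta$ be as in Proposition 1 and let $0<p,q<\infty$. The inequality $\|f\|_{q,\beta}\le\|f\|_{p,\alpha}$ holds for all $f\in A^p_\alpha$ if and only if $q/\beta\le p/\alpha$. When $q/\beta=p/\alpha$, equality holds exactly for the multiples of the functions $\det(1-za^*)^{-2\alpha/p}$.*

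*(b) Let $\nu\ge r+n$ be an integer and let $\rho$ be a density matrix on $\mathcal H_\nu$. For every real $s\ge(r+n)/\nu$ with $s\ne1$,*
$$S_s(\rho)\ \ge\ \frac1{s-1}\sum_{j=1}^r\sum_{k=1}^n\log\frac{s\nu+1-j-k}{\nu+1-j-k},$$
*with equality if and only if $\rho=|a\rangle\langle a|$ for some $a$. Moreover*
$$S_1(\rho)\ \ge\ \sum_{j=1}^r\sum_{k=1}^n\frac{\nu}{\nu+1-j-k},$$
*and the coherent states attain this value.*

*Proof.* For (a), take $\varphi=(p/\alpha)\log|f|$. This gives the case $q/\beta=p/\alpha$, and smaller $q$ follow from Hölder's inequality. The condition is necessary because
$$\|1+\varepsilon z_{11}\|_{p,\alpha}=1+\frac{p\,\varepsilon^2}{4\alpha}+O(\varepsilon^4).$$

For (b), take $\varphi=\nu^{-1}\log\sum_k\rho_k|f_k|^2$. Then $\Lambda_\varphi(\nu)=0$ and
$$\int Q_\rho^s\,c_\nu\,d\iota=\frac{c_\nu}{c_{s\nu}}\,e^{s\nu\Lambda_\varphi(s\nu)} .$$
We apply Proposition 1 to the weights $\nu$ and $s\nu$. In the case of equality, $Q_\rho$ is the Husimi function of a coherent state, and $Q_\rho$ determines $\rho$.

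Finally, as $s\downarrow1$, the function $(Q_\rho-Q_\rho^s)/(s-1)$ increases to $-Q_\rho\log Q_\rho$. This gives the statement on $S_1$. ∎

### B. Weighted norms on the larger ball

For the rest of the proof we fix an integer $m\ge r+n$ and a real number $\beta$ such that
$$\beta>r+n,\qquad 0<|\beta-m|\le1 . \tag{9}$$
From here on, $\beta$ may lie on either side of $m$. We set
$$l=m-n,\qquad\kappa=\beta-n>r,\qquad s=\beta/m .$$

Let $\mathcal O$ be the algebra of functions holomorphic near the closure of $D_{r,m}$. For $G\in\mathcal O$, the restriction of $G$ to the fibre over $z\in D_{r,n}$ is
$$G_z(\zeta)=G\big(z,(1-zz^*)^{1/2}\zeta\big).$$
These functions are holomorphic and bounded on some $(1+\delta)D_{r,l}$, uniformly in $z$.

**Definition 2.** For a $\mu_\beta$-integrable function $\chi$ on $D_{r,n}$ and for $G\in\mathcal O$, let
$$I(\chi;G)=\int_{D_{r,n}}\chi(z)\,\|G_z\|_\kappa^2\,d\mu_\beta(z).$$

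Thus $I(\,\cdot\,;G)$ is a positive measure on the small ball. By (5) for large $\beta$, and then by analytic continuation, its mass is
$$I(1;G)=\|G\|_\beta^2 . \tag{10}$$

Given $X\in D_{r,m}$, we write $x$ for its first $n$ columns, $Y_A\in\mathcal O$ for the entries of $g_{-X}(Z)$, and $J=j_X^\beta$. For $P\in\mathcal O$ we define
$$C_X(\chi;P)=\sum_A I(\chi;Y_AJP)-\frac{rm}\beta\,I(\chi;JP). \tag{11}$$
This compares the second moment about $X$ with that of a coherent state. Without a weight it can be computed exactly, with the following outcome.

**Lemma 2.** *There are constants $M,c>0$, depending only on $r,m,\beta$, such that for all $X$ and all $G,P\in\mathcal O$,*
$$\|Y_AG\|_\beta\le M\|G\|_\beta,\qquad |C_X(1;P)|\ge c\,\big\|J\,(P-P(X))\big\|_\beta^2 .$$

The computation is in Appendix B. The main step is that $C_X$ keeps a definite sign in the presence of a plurisubharmonic weight.

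**Proposition 3.** *Let $\psi$ be smooth and strictly plurisubharmonic near the closure of $D_{r,n}$. There is $c>0$ such that, for all $X\in D_{r,m}$ and $P\in\mathcal O$,*
$$\operatorname{sgn}(\beta-m)\,C_X(e^\psi;P)\ \ge\ c\Big(\big\|J(P-P(X))\big\|_\beta^2+\sum_A\big\|(z_A-x_A)JP\big\|_\beta^2\Big), \tag{12}$$
*where the sum runs over the entries of $z$.*

*Proof.* We first integrate the metric over a fibre. Let $\omega$ be a $(1,0)$-form with coefficients in $\mathcal O$, and take for the moment $\beta$ large. We set
$$B_z(\omega)=\int_{D_{r,l}}(\omega,\omega)\big(z,(1-zz^*)^{1/2}\zeta\big)\,d\mu_\kappa(\zeta).$$

Let $a=(z,0)$ and $Z_0=(0,\zeta)$, so that $Z_0a^*=0$. By (2), $g_a(Z_0)=(z,(1-zz^*)^{1/2}\zeta)$, and the differential of $g_a$ at $Z_0$ is
$$\delta Z\longmapsto(1-zz^*)^{1/2}\,\delta Z\,(1-a^*Z_0)(1-a^*a)^{1/2}.$$
This is polynomial in $\zeta$, with coefficients bounded in $z$. At $Z_0$ we can therefore write
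$$g_a^*\omega=\sum u_{ic}(\zeta)\,dz_{ic}+\sum v_{ic}(\zeta)\,dw_{ic},$$
where $u$ and $v$ are holomorphic and bounded on some $(1+\delta)D_{r,l}$, uniformly in $z$. Since $g_a$ is an isometry, the integrand of $B_z$ equals
$$\sum u_{ic}\,\overline{u_{jc}}\,(1-\zeta\zeta^*)_{ij}+\sum v_{ic}\,\overline{v_{jd}}\,(1-\zeta\zeta^*)_{ij}(1-\zeta^*\zeta)_{dc}. \tag{13}$$

To recognize Hilbert norms in (13), we border $\zeta$ with a column $\eta$ and a row $\theta$:
$$\begin{pmatrix}\zeta&\eta\\ \theta&*\end{pmatrix}\in D_{r+1,l+1}.$$
Give this matrix the law $\mu_\kappa$. We use (5), its transpose, and the fact that matrix entries have covariance $\delta_{AB}/\nu$ under $\mu_\nu$. They show that $\zeta$ has law $\mu_\kappa$, and that
$$\mathbb E[\eta_i\bar\eta_j\mid\zeta]=\frac{(1-\zeta\zeta^*)_{ij}}{\kappa-l},\qquad
\mathbb E[\theta_c\bar\theta_d\mid\zeta,\eta]=\frac{(1-\zeta^*\zeta)_{dc}}{\kappa-r}.$$
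As $\kappa-l=\beta-m$, we obtain $B_z=(\beta-m)E_z$, where
$$E_z(\omega)=\sum_c\Big\|\sum_iu_{ic}\,\eta_i\Big\|_\kappa^2+(\kappa-r)\Big\|\sum_{i,c}v_{ic}\,\eta_i\theta_c\Big\|_\kappa^2 . \tag{14}$$

The norms in (14) are those of (7) on $D_{r+1,l+1}$. They are analytic for $\operatorname{Re}\kappa>r$ and positive for $\kappa>r$. Hence (14) defines a positive semi-definite Hermitian form $E_z$ for every $\beta>r+n$. It depends only on the values of the coefficients of $\omega$ on the fibre over $z$.

Next we apply (4) on $D_{r,m}$, with $a=X$ and $F=e^{\psi(z)}|P(Z)|^2$. Writing $\psi_{A\bar B}=\partial_A\bar\partial_B\psi$, we have
$$\mathcal LF=e^\psi\Big[(dP+P\,\partial\psi,\ dP+P\,\partial\psi)+|P|^2\sum_{A,B}\psi_{A\bar B}\,(dz_A,dz_B)\Big].$$
The derivatives of $\psi$ are constant on each fibre. Using (5), we find for large $\beta$
$$C_X(e^\psi;P)=\frac{\beta-m}{\beta^2}\int e^\psi\Big[E_z\big(J(dP+P\,\partial\psi)\big)+\sum_{A,B}\psi_{A\bar B}\,E_z(JP\,dz_A,\,JP\,dz_B)\Big]d\mu_\beta(z). \tag{15}$$

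Keep $\psi$, $P$ and $X$ fixed, and read $J$ as $j_X^{\bar\beta}$ in the antilinear arguments. Both sides of (15) are then holomorphic for $\operatorname{Re}\beta>r+n$, by the last point of Section II A. Thus (15) holds under assumption (9). So far $\psi$ could be any smooth real function, in particular $\psi=0$.

It remains to estimate. Let
$$\mathcal E=\int\Big[E_z(J\,dP)+\sum_AE_z(JP\,dz_A)\Big]d\mu_\beta(z).$$
The functions $\psi$ and $\partial_A\psi$ are bounded, so the triangle inequality for $E_z$ gives
$$E_z(J\,dP)\le2E_z\big(J(dP+P\,\partial\psi)\big)+\text{const}\cdot\sum_AE_z(JP\,dz_A).$$
The matrix $\psi_{A\bar B}$ is bounded below by a positive multiple of the identity. Therefore (15) yields
$$\operatorname{sgn}(\beta-m)\,C_X(e^\psi;P)\ge c'\mathcal E,$$
with $c'>0$ independent of $X$ and $P$.

Now use (15) with $\psi=0$, first for $P$ and then for $(z_A-x_A)P$. On each fibre, $z_A-x_A$ is a constant of modulus at most $2$. Hence
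$$|C_X(1;P)|+\sum_A\big|C_X\big(1;(z_A-x_A)P\big)\big|\le\text{const}\cdot\mathcal E .$$
Since $(z_A-x_A)P$ vanishes at $X$, Lemma 2 gives (12). ∎

### C. The second variation

We first need the comparison with the Hardy space up to an unspecified constant.

**Lemma 3.** *There is $K<\infty$ such that, for all $G\in\mathcal O$,*
$$\|G\|_\beta\le K\|G\|_{L^{2/s}(\sigma)}\quad\text{if }\beta>m,\qquad\qquad\|G\|_{L^{2/s}(\sigma)}\le K\|G\|_\beta\quad\text{if }\beta<m .$$

This is proved by interpolation in Appendix C.

Given $\varphi$ on $D_{r,n}$ and $h\in\mathcal O$, we set
$$U(h)=\int e^{m\varphi(z)}\,|e^{mh(Z)}|^2\,d\sigma(Z),\qquad V(h)=I\big(e^{\beta\varphi};e^{\beta h}\big),\qquad R(h)=\frac{V(h)}{U(h)^s}.$$
Under $\sigma$ the matrix $z$ has law $\mu_m$, so that
$$R(0)=\exp\big(\beta\,[\Lambda_\varphi(\beta)-\Lambda_\varphi(m)]\big). \tag{16}$$

**Proposition 4.** *Let $\varphi$ be smooth and strictly plurisubharmonic near the closure of $D_{r,n}$. For all $h\in\mathcal O$, we have $R(h)\le1$ if $\beta>m$, and $R(h)\ge1$ if $\beta<m$.*

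*Proof.* Let $R_*$ be the supremum of $R$ if $\beta>m$, and its infimum if $\beta<m$. Write $G=e^{\beta h}$. Since $\varphi$ is bounded, $V(h)$ is comparable to $\|G\|_\beta^2$ by (10), and $U(h)^s$ is comparable to $\|G\|^2_{L^{2/s}(\sigma)}$. Lemma 3 then gives $0<R_*<\infty$.

Take a sequence of functions $h$ along which $R(h)\to R_*$. Adding constants to them, we may assume that $V(h)=1$. For each $h$, Lemma 1 provides a point $X$ such that
$$\int Y_A\,e^{m\varphi}|e^{mh}|^2d\sigma=0\qquad\text{for all }A .$$

For small complex $\varepsilon$, consider $h_{A,\varepsilon}=h+m^{-1}\log(1+\varepsilon Y_A)\in\mathcal O$. By the choice of $X$,
$$U(h_{A,\varepsilon})=U(h)\big(1+|\varepsilon|^2a_A\big),\qquad a_A\ge0,\qquad\sum_Aa_A=r .$$
The last equality holds because $\sum_A|Y_A|^2=r$ on the Stiefel manifold.

On the other hand, $e^{\beta h_{A,\varepsilon}}=(1+\varepsilon Y_A)^sG$. The average of $V(h_{A,\varepsilon})$ over the phase of $\varepsilon$ is therefore
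$$\sum_{k\ge0}\binom sk^2|\varepsilon|^{2k}\,I(e^{\beta\varphi};Y_A^kG)=1+s^2|\varepsilon|^2I(e^{\beta\varphi};Y_AG)+O(|\varepsilon|^4).$$
By the first bound of Lemma 2, the remainder is uniform along the sequence.

The definition of $R_*$ gives
$$\operatorname{sgn}(\beta-m)\Big[V(h_{A,\varepsilon})-\frac{R_*}{R(h)}\big(1+|\varepsilon|^2a_A\big)^s\Big]\le0 .$$
We average over the phase, sum over $A$, and note that $r/s=rm/\beta$. With $P=G/J$, the result is
$$\operatorname{sgn}(\beta-m)\,C_X(e^{\beta\varphi};P)\le\text{const}\cdot\Big(|\varepsilon|^2+|\varepsilon|^{-2}\Big|\frac{R_*}{R(h)}-1\Big|\Big). \tag{17}$$

We now pass to the limit along the sequence, and then let $\varepsilon\to0$. Proposition 3, applied with $\psi=\beta\varphi$, shows that
$$\|G-P(X)J\|_\beta\to0,\qquad\|(z_A-x_A)G\|_\beta\to0 . \tag{18}$$

By (10), the second limit says that $I(|z-x|^2;G)\to0$. The measure $I(\,\cdot\,;G)$ is positive with bounded mass, and $e^{\beta\varphi}$ is Lipschitz. Using also the first limit and $\|J\|_\beta=1$, we get
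$$1=I(e^{\beta\varphi};G)=e^{\beta\varphi(x)}\|G\|_\beta^2+o(1)=e^{\beta\varphi(x)}|P(X)|^2+o(1). \tag{19}$$

Suppose that $\beta>m$. The map $g_{-X}$ sends $|j_X|^{2m}d\sigma$ to $d\sigma$, and $\sigma$ is invariant under multiplication by phases. The sub-mean value inequality therefore gives
$$U(h)=\int\big(e^{m\varphi}|P|^{2/s}\big)\circ g_X\;d\sigma\ \ge\ e^{m\varphi(x)}|P(X)|^{2/s}.$$
By (19), $U(h)^s\ge1-o(1)$, and so $R_*\le1$.

Suppose that $\beta<m$. By Lemma 3, the limits (18) also hold in $L^{2/s}(\sigma)$, where $J$ has norm one. Since $e^{\beta\varphi/2}$ is Lipschitz,
$$U(h)^{s/2}=\big\|e^{\beta\varphi/2}G\big\|_{L^{2/s}(\sigma)}=e^{\beta\varphi(x)/2}|P(X)|+o(1).$$
By (19) this tends to $1$, and so $R_*=1$. ∎

### D. Back to the original ball

*Proof of Proposition 1.* Let $m$ and $\beta$ satisfy (9). By (16) and Proposition 4,
$$\operatorname{sgn}(\beta-m)\big[\Lambda_\varphi(\beta)-\Lambda_\varphi(m)\big]\le0 \tag{20}$$
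whenever $\varphi$ is smooth and strictly plurisubharmonic near the closed ball.

For a general $\varphi$ and $0<t<1$, the function $\varphi(tz)$ is a decreasing limit of such functions: we mollify it and add a small multiple of $|z|^2$. Hence (20) holds for $\varphi(tz)$, by dominated convergence.

The circle means of a subharmonic function are continuous and non-decreasing in the radius. So $\int e^{\nu\varphi(tz)}d\mu_\nu$ increases to $\int e^{\nu\varphi}d\mu_\nu$ as $t\uparrow1$, and the comparison (20) holds for $\varphi$ itself, with infinite values allowed.

Now take the two weights $\alpha<\beta$ of the statement. The integers contained in $[\alpha,\beta]$ cut it into intervals of length at most one, each with an integer endpoint. We apply (20) to each interval, taking for $m$ its left endpoint if that is an integer, and its right endpoint otherwise. This proves (8).

If $\varphi=c+\log|j_a|^2$, then (3) and the invariance of $d\iota$ show that $\Lambda_\varphi\equiv c$. That there are no other cases of equality is proved in Appendix D. ∎

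## Discussion

We have shown that in every scalar holomorphic discrete series of $\mathrm{SU}(r,n)$, the coherent states maximize the $L^s$ norm of the Husimi function for all real $s>1$. The same inequality gives the orders $(r+n)/\nu\le s<1$, the Wehrl entropy, and the contractive embeddings between Bergman spaces with arbitrary exponents.

Some cases are not covered.

* For the universal cover of $\mathrm{SU}(r,n)$, whose weights are real, Proposition 1 compares any two weights $\ge r+n$ that differ by at least one. It says nothing about two weights lying strictly between the same consecutive integers, because one side of the comparison must be a Hardy norm.

* We have excluded the weights between $r+n-1$ and $r+n$, for which our proof that (14) is positive fails. The Rényi orders with $r+n-1<s\nu<r+n$ are therefore left open in higher rank.

* We have not proved that the coherent states are the only minimizers at $s=1$.

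It would be interesting to treat $\mathrm{Sp}(2n,\mathbb R)$ and $\mathrm{SO}^*(2n)$. Their domains can also be enlarged, but the fibres are no longer matrix balls, so Definition 2 would need a substitute. Vector-valued discrete series, and convex functions other than powers, also lie outside the present argument.

## Appendix A: Proof of Lemma 1

Consider the smooth function on the open ball
$$\Phi(a)=\int\log|\det(1-za^*)|^2\,d\varpi(z)-\log\Delta(a).$$

There is $\delta\in(0,1)$ such that, for every $a$, the set where $|\det(1-za^*)|\ge\delta$ has $\varpi$-measure at least $3/4$. In the first case of the lemma, it suffices to take a compact subset of the open ball of measure at least $3/4$. In the second case, $\log|\det(1-za^*)|$ has $\sigma$-mean zero and is at most $r\log2$. Its $L^1(\sigma)$ norm is then at most $2r\log2$, and we apply Markov's inequality.

On the remaining set we use Weyl's inequalities for singular values. If $t_j$ are the singular values of $a$, they give
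$$|\det(1-za^*)|\ge\prod_j(1-t_j)\ge2^{-r}\Delta(a).$$
Altogether $\Phi(a)\ge-\tfrac12\log\Delta(a)-\text{const}$, so $\Phi$ attains its minimum at some interior point $a$.

By (3),
$$\Phi(g_a(b))=\int\log\big|\det\big(1-g_{-a}(z)\,b^*\big)\big|^2d\varpi(z)-\log\Delta(b)+\text{const}.$$
The derivative at $b=0$ vanishes, which means that $\int g_{-a}\,d\varpi=0$. ∎

## Appendix B: Proof of Lemma 2

On polynomials, the quadratic form $\sum_A\|Z_Af\|_\beta^2$ is invariant under $\mathrm U(r)\times\mathrm U(m)$. It therefore equals $\sum_\lambda t_\lambda\|f_\lambda\|_\beta^2$, where each $t_\lambda$ is rational in $\beta$.

For large $\beta$, summing over an orthonormal basis of $\mathcal P_\lambda$ gives
$$t_\lambda=\frac{\int|Z|^2s_\lambda(ZZ^*)\,d\mu_\beta}{\int s_\lambda(ZZ^*)\,d\mu_\beta},\qquad\int s_\lambda(ZZ^*)\,d\mu_\beta=\frac{(r)_\lambda(m)_\lambda}{H_\lambda\,(\beta)_\lambda}.$$
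By the Pieri rule,
$$t_\lambda=\sum_\square\pi_\square\,\frac{(r+c_\square)(m+c_\square)}{\beta+c_\square},\qquad\pi_\square=\frac{H_\lambda}{H_{\lambda+\square}} .$$
The sum is over all boxes $\square=(i,j)$ that can be added to $\lambda$, and $c_\square=j-i$. A box in row $r+1$ contributes zero.

The weights $\pi_\square$ form Kerov's transition measure [19], whose Cauchy transform is
$$\sum_\square\frac{\pi_\square}{\beta+c_\square}=\frac{\Pi_\lambda}{\beta},\qquad\Pi_\lambda=\prod_{(i,j)\in\lambda}\frac{(\beta+j-i)^2}{(\beta+j-i)^2-1}.$$
Expanding at $\beta=\infty$ shows that $\sum\pi_\square=1$ and $\sum\pi_\square c_\square=0$. We also have
$$\frac{(r+c)(m+c)}{\beta+c}=c+r+m-\beta+\frac{(\beta-r)(\beta-m)}{\beta+c}.$$
Combining these, we obtain
$$t_\lambda-\frac{rm}\beta=\frac{(\beta-r)(\beta-m)}\beta\,(\Pi_\lambda-1). \tag{21}$$
This is an identity between rational functions, so it holds for all $\beta>r$.

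For $\beta>r$, every factor of $\Pi_\lambda$ exceeds one. Telescoping along the rows gives, for $\lambda\ne\emptyset$,
$$\frac{\beta^2}{\beta^2-1}\le\Pi_\lambda\le\frac\beta{\beta-r}.$$
Thus the $t_\lambda$ are bounded. The numbers (21) vanish for $\lambda=\emptyset$. For $\lambda\neq\emptyset$ they all have the same sign and are bounded away from zero.

This proves the lemma for $X=0$. For general $X$, we conjugate by the unitary map $f\mapsto J\,(f\circ g_{-X})$, which turns multiplication by $Z_A$ into multiplication by $Y_A$. ∎

## Appendix C: Proof of Lemma 3

For $0<t<1$ and $0\le\operatorname{Re}\tau\le m$, consider the operator on the Stiefel manifold
$$T_\tau f(Z)=\int\det(1-tZW^*)^{-\tau}f(W)\,d\sigma(W).$$

If $\tau=iy$, its kernel is bounded by $e^{\pi r|y|/2}$, because the $r$ eigenvalues of $1-tZW^*$ have positive real part. This bounds $T_{iy}$ from $L^1$ to $L^\infty$.

By (6) and (7), $T_\tau$ acts on $\mathcal P_\lambda$ as $t^{|\lambda|}(\tau)_\lambda/(m)_\lambda$, and it vanishes on the orthogonal complement of the polynomials. If $\tau=m+iy$, its norm on $L^2$ is therefore at most
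$$\prod_{k\ge1}\big(1+y^2/k^2\big)^{r/2}\le e^{\pi r|y|/2}.$$

We apply Stein's interpolation theorem for analytic families [20]. For real $\tau\in(0,m)$ and $2/p=2-\tau/m$, it bounds $T_\tau$ from $L^p$ to the dual space $L^{p'}$, uniformly in $t$. When $\tau>r-1$ the eigenvalues are positive. Letting $t\uparrow1$ in $\langle T_\tau f,f\rangle$, we get
$$\sum_\lambda\frac{(\tau)_\lambda}{(m)_\lambda}\,\|f_\lambda\|_{L^2(\sigma)}^2\le\text{const}\cdot\|f\|_{L^p(\sigma)}^2, \tag{22}$$
where $f_\lambda$ is the orthogonal projection of $f$ on $\mathcal P_\lambda$. We compare this with
$$\|G\|_\beta^2=\sum_\lambda\frac{(m)_\lambda}{(\beta)_\lambda}\,\|G_\lambda\|_{L^2(\sigma)}^2 .$$

If $\beta>m$, take $\tau=2m-\beta$. Then $\tau\ge m-1>r-1$ and $p=2/s$. By Stirling's formula, both $(\tau)_\lambda/(m)_\lambda$ and $(m)_\lambda/(\beta)_\lambda$ are comparable to $\prod_{i=1}^r(1+\lambda_i)^{m-\beta}$. So (22) with $f=G$ is the first inequality.

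If $\beta<m$, take $\tau=\beta$, so that $p'=2/s$. By the Cauchy–Schwarz inequality and (22),
$$\Big|\int G\bar f\,d\sigma\Big|\le\text{const}\cdot\|G\|_\beta\,\|f\|_{L^p(\sigma)} .$$
The second inequality follows by duality. ∎

## Appendix D: The cases of equality in Proposition 1

Suppose that the two sides of (8) are finite and equal. Every step of the chain in Section III D is then an equality. Hence $\Lambda_\varphi(m)=\Lambda_\varphi(\beta)<\infty$ for some pair $m,\beta$ satisfying (9).

Replacing $\varphi$ by $\varphi\circ g_a+\log|j_{-a}|^2$ replaces $e^\varphi\Delta$ by $(e^\varphi\Delta)\circ g_a$. This changes neither $\Lambda_\varphi$ nor the family of claimed extremals. By Lemma 1 we may thus assume that
$$\int z\,e^{m\varphi}d\mu_m=0,$$
and we must show that $\varphi$ is constant. The symmetry $w\mapsto-w$ then also gives $\int Z\,e^{m\varphi(z)}d\sigma=0$.

As $t\uparrow1$, $\varphi(t\,\cdot)$ converges to $\varphi$ in $L^1_{\rm loc}$, hence almost everywhere along a subsequence. The integrals of $e^{\nu\varphi(t\,\cdot)}$ converge as well. By Scheffé's lemma and the smoothing of Section III D, we can therefore choose smooth strictly plurisubharmonic functions $\varphi_k$, defined near the closed ball, such that
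$$e^{\nu\varphi_k}\to e^{\nu\varphi}\quad\text{in }L^1(\mu_\nu),\qquad\nu=m,\ \beta .$$
It follows that Proposition 4 also holds for $\varphi$.

Since $R(0)=1$, the function $h=0$ is an exact extremum. We repeat the expansion leading to (17) with $X=0$. Its remainder is controlled because the fibre norms of $Z_A^k$ grow at most geometrically in $k$, uniformly in $z$. We obtain
$$\operatorname{sgn}(\beta-m)\,C_0(e^{\beta\varphi};1)\le0 .$$

The squared fibre norms of the coordinates $Z_A$ add up to $|z|^2+l(r-|z|^2)/\kappa$. Hence
$$C_0(e^{\beta\varphi};1)=\frac{\beta-m}\kappa\int\Big(|z|^2-\frac{rn}\beta\Big)e^{\beta\varphi}d\mu_\beta ,$$
and the last integral is at most zero.

Now apply (4) on $D_{r,n}$, with $a=0$, to $F_k=e^{\beta\varphi_k}$. The functions $\mathcal LF_k$ are non-negative, so the previous inequality forces $\int\mathcal LF_k\,d\mu_\beta\to0$. Therefore $F=e^{\beta\varphi}$ satisfies $\mathcal LF=0$ in the sense of distributions.

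As $F$ is plurisubharmonic and the trace of its Levi form vanishes, $F$ is pluriharmonic. It is non-negative and not identically zero, hence positive. Then
$$\partial_A\bar\partial_B\log F=-F^{-2}\,\partial_AF\;\overline{\partial_BF}.$$
Since $\log F$ is plurisubharmonic, $\partial F=0$. Thus $\varphi$ is constant. ∎
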